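\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{natbib}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\nto}{\not\to}
\newcommand{\tp}{\tilde p}

\begin{document}

\title[Critical extinction and shape theorem for an epidemic]{Critical extinction and a quantitative shape theorem for an epidemic model in dimension $d\ge 3$}
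\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the susceptible-infected-recovered epidemic on $\Z^d$, $d\ge3$, with an arbitrary law for the durations of infection. We show that it dies out at the critical rate, so that the shape theorem holds whenever survival is possible, and we prove that theorem with an error of order $\sqrt{t\log t}$. We also find the exact moment conditions under which the infected individuals stay near the boundary of the shape. The main tool is a gluing inequality for percolation on finite oriented graphs, a setting in which the Kozma--Nitzan inequality is false.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The general epidemic of \citet{Mol} describes a disease that spreads by contact and gives permanent immunity. One individual lives at each site of $\Z^d$, and at time $0$ only the one at the origin is infected. An infected individual remains so for a random duration, during which it contaminates each healthy neighbor at rate $\lambda$. After that it is immune. The durations are independent and have a common law. One wants to know for which $\lambda$ the infection can survive, and how it spreads when it does.

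\citet{Kuu} established the existence of a critical rate $\lambda_c$ for $d\ge2$. He identified the set of individuals ever infected with a cluster of an oriented percolation model, in which the bonds leaving a given site are dependent. For $\lambda>\lambda_c$, a shape theorem was obtained in the plane by \citet{CD}, and by \citet{Zha} for contacts of finite range. In dimension $d\ge3$ it is due to \citet{Cha} for constant durations and to \citet{ACS} for arbitrary ones. The theorem of the last paper locates the region reached at time $t$ up to an error $o(t)$. If the durations have a moment of order $d$, it also places the individuals still infected within $o(t)$ of the boundary of this region. It does not cover a possible survival at $\lambda_c$, it gives no rate, and it does not say whether the moment is needed.

For constant durations, extinction at $\lambda_c$ amounts to the absence of an infinite cluster in critical Bernoulli bond percolation. \citet{KN} reduced this problem to the inequality
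\begin{equation}\label{eq:KN}
P(s\leftrightarrow w)\ge P(s\leftrightarrow A)\min_{a\in A}P(a\leftrightarrow w)
\end{equation}
on finite non-oriented graphs. The inequality was proved in 2026 by AI systems \citep{Led,OAI}; see the expositions by \citet{BR}, \citet{Gou} and \citet{Jor}. These proofs extend to hypergraphs, but they rely on the fact that two connected vertices have the same cluster. With random durations, for instance exponential ones, connections have a direction. On oriented graphs the analogue of \eqref{eq:KN} is false (Remark \ref{rk:false}).

In the present work we settle the three points left open by \citet{ACS}. We prove that the critical epidemic dies out for every law of the durations, so that survival is the only hypothesis needed for the shape theorem. We reduce the error to $O(\sqrt{t\log t})$, with no assumption on the durations. Finally, for $1/2<a\le1$, we show that the infected individuals lie in a layer of width $o(t^a)$ if and only if the durations have a moment of order $d/a$.

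The main new ingredient is a substitute for \eqref{eq:KN} that holds on all finite oriented graphs (Theorem \ref{th:gluing}). It compares logarithms of disconnection probabilities. Its proof is an entropy estimate, carried out one bond at a time, and does not use \eqref{eq:KN}. We insert it in the renormalization scheme of \citet{KN}, which goes back to \citet{GM}. For constant durations this gives another proof of the known result.

For the rate we follow the approach developed in first passage percolation by \citet{Kes} and \citet{Ale}. The order $\sqrt{t\log t}$ is the one obtained for finite independent passage times by \citet{Tes}; see also \citet{DK}, and \citet{GaM} for the chemical distance. We borrow a midpoint argument from \citet{Tes}. As in \citet{Dem} and \citet{CN}, we control the cost of going around closed bonds by estimates on lattice animals \citep{CGGK}.

Section \ref{sec:model} contains the definitions and the two main theorems. In Section \ref{sec:perco} we prove the gluing inequality and recall what we need about the supercritical phase. The shape theorem is proved in Section \ref{sec:shape}. The renormalization that gives extinction at $\lambda_c$ is carried out in Appendix \ref{sec:app}.

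\section{The set-up: definitions and results}\label{sec:model}

Let $d\ge3$. We write $o$ for the origin, ${\rm e}_1,\dots,{\rm e}_d$ for the canonical basis, $\|\cdot\|$ for the $l^1$ norm, and $x\sim y$ if $\|x-y\|=1$. Let $B_x(n)=x+\{-n,\dots,n\}^d$ and $B(n)=B_o(n)$. Let $\partial B_x(n)$ be the set of sites at $l^\infty$ distance $n$ from $x$.

The model is built from independent random variables $T_x$, $x\in\Z^d$, and $e(x,y)$, $x\sim y$. The durations $T_x$ have a common law on $[0,\infty]$ with $P(T_o=0)<1$. The $e(x,y)$ are exponential with parameter $\lambda>0$. The oriented bond $(x,y)$ is \emph{open}, with passage time $e(x,y)$, if $e(x,y)<T_x$, and \emph{closed} otherwise. The sets
\[
\cN(x)=\{y\sim x:(x,y)\text{ is open}\}
\]
are independent. They are increasing functions of the variables $T_x$ and $-e(x,y)$, so increasing events satisfy the FKG inequality.

We write $x\to y$ if an open oriented path, possibly with no bond, leads from $x$ to $y$, and similarly for sets. We add ``within $\Lambda$'' if all the sites of the path, except perhaps the last, are in $\Lambda$. We write $x\to\infty$ if $x\to y$ for infinitely many $y$, and $\infty\to x$ if $y\to x$ for infinitely many $y$. The \emph{travel time} $\tau(x,y)$ is the infimum, over the open paths from $x$ to $y$, of the sum of their passage times.

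Site $x$ becomes infected at time $\tau(o,x)$. So the set of sites ever infected is $C_o=\{x:o\to x\}$, and the sets of infected and of immune sites at time $t$ are
\[
\Upsilon_t=\{x:\tau(o,x)\le t<\tau(o,x)+T_x\},\qquad \Xi_t=\{x:\tau(o,x)+T_x\le t\}.
\]
The epidemic \emph{survives} if $C_o$ is infinite. Put
\[
\theta(\lambda)=P(o\to\infty),\qquad \lambda_c=\inf\{\lambda>0:\theta(\lambda)>0\}.
\]

\begin{theorem}\label{th:critical}
For every law of the durations and every $\lambda>0$, we have $\theta(\lambda)>0$ if and only if $\lambda>\lambda_c$. In particular, if $0<\lambda_c<\infty$, the critical epidemic dies out almost surely.
\end{theorem}

\begin{theorem}\label{th:shape}
Assume that $\theta(\lambda)>0$. There exist a norm $\mu$ on $\R^d$, with closed unit ball $D$, and a constant $K$ with the following properties.

(i) Almost surely, for all large $t$,
\begin{equation}\label{eq:shape}
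\bigl(t-K\sqrt{t\log t}\,\bigr)D\cap C_o\ \subset\ \Xi_t\cup\Upsilon_t\ \subset\ \bigl(t+K\sqrt{t\log t}\,\bigr)D\cap C_o .
\end{equation}

(ii) Let $1/2<a\le1$ and $0<\eps<1$. If $E(T_o^{d/a})<\infty$, then almost surely, for all large $t$,
\begin{equation}\label{eq:layer}
\Upsilon_t\subset (t+\eps t^a)D\setminus(t-\eps t^a)D .
\end{equation}
If $E(T_o^{2d})<\infty$, this holds with $K\sqrt{t\log t}$ in place of $\eps t^a$.

(iii) Let $a$ and $\eps$ be as in (ii). If $E(T_o^{d/a})=\infty$, then almost surely on the event of survival, $\Upsilon_t$ meets $(t-\eps t^a)D$ at arbitrarily large times.
\end{theorem}

Theorem 2.2 of \citet{ACS} assumes $\lambda>\lambda_c$. It consists of \eqref{eq:shape} with $\eps t$ in place of $K\sqrt{t\log t}$, and of the case $a=1$ of \eqref{eq:layer}. When $\theta(\lambda)=0$ the set $C_o$ is finite and \eqref{eq:shape} is trivial, so no value of $\lambda$ is left out. We do not claim that the order of the error in \eqref{eq:shape} is optimal. As in first passage percolation, the true exponent is expected to be smaller than $1/2$.

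\section{Percolation estimates}\label{sec:perco}

\subsection{A gluing inequality}\label{subsec:gluing}

Let $G$ be a finite oriented graph with vertex set $V$; parallel bonds are allowed. Its bonds are open independently, with arbitrary probabilities. For $S,W\subset V$ put
\[
Z(S,W)=P(S\nto W).
\]

\begin{theorem}\label{th:gluing}
Let $S,A,W\subset V$ with $Z(S,W)>0$, and let $q>0$. If $P(a\to W\mid S\nto W)\ge q$ for all $a\in A$, then
\[
Z(S,A\cup W)\ \ge\ Z(S,W)^{1+252/q^3}.
\]
\end{theorem}

The exponent depends neither on the graph nor on the size of $A$.

\begin{remark}\label{rk:false}
Take four vertices $s,a_1,a_2,w$ and $A=\{a_1,a_2\}$. Let the bonds $(s,a_i)$ and $(a_i,w)$ be open with probability $1/2$, and the bonds $(a_i,s)$ with probability $1$. Then $P(s\to w)=7/16$, while $P(s\to A)P(a_i\to w)=(3/4)(5/8)=15/32$. So \eqref{eq:KN} fails on oriented graphs.
\end{remark}

We need one correlation inequality. It is a consequence of the conditional positive association theorem of \citet{BHK}, of which we include a short proof.

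\begin{lemma}\label{lem:BHK}
If $W\subset W'$, $Z(S,W')>0$ and $v\in V$, then
\[
\frac{Z(S\cup\{v\},W')}{Z(S,W')}\le\frac{Z(S\cup\{v\},W)}{Z(S,W)} .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:BHK}]
Let $C_S=\{x:S\to x\}$. For $u\in V$ and $C\subset V$, let $\varphi_u(C)$ be the probability that no open path from $u$ to $W$ avoids $C$. This is an increasing function of $C$. The event $\{C_S=C\}$ depends only on the bonds starting in $C$, and on it no open bond leaves $C$. Hence
\begin{equation}\label{eq:phi}
P(u\nto W\mid C_S)=\varphi_u(C_S)\quad\text{on }\{S\nto W\}.
\end{equation}

We claim that, given $S\nto W$, increasing functions of $C_S$ are positively correlated. We use induction on the number of bonds, for all $S$ at once. If no bond leaves $S$, there is nothing to prove. Otherwise take a bond $b=(s,u)$ with $s\in S$ and $u\notin S$. According as $b$ is closed or open, the conditional law of $C_S$ is one of the following two laws, both computed in $G-b$:
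\[
\nu_0=\text{law of }C_S\text{ given }S\nto W,\qquad
\nu_1=\text{law of }C_{S\cup\{u\}}\text{ given }S\cup\{u\}\nto W .
\]
If one of the two cases has probability $0$, the induction hypothesis applies directly. If not, both laws are positively associated. For increasing $f$, using $C_{S\cup\{u\}}\supset C_S$ and \eqref{eq:phi} in $G-b$, we get
\[
\nu_1(f)\ge \nu_0(f\varphi_u)/\nu_0(\varphi_u)\ge\nu_0(f).
\]
By the law of total covariance, a mixture of two positively associated and stochastically ordered laws is positively associated. This proves the claim.

The indicator of $\{S\nto W'\}$ is a decreasing function of $C_S$. By the claim and \eqref{eq:phi},
\[
P(S\nto W',\,v\nto W\mid S\nto W)\le P(S\nto W'\mid S\nto W)\,P(v\nto W\mid S\nto W).
\]
The event on the left contains $\{S\cup\{v\}\nto W'\}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:gluing}]
We may take $q=\min_{a\in A}P(a\to W\mid S\nto W)$. By continuity we may assume that all the bond probabilities are less than $1$. Replacing each bond by several parallel ones, we may then assume that they are at most $1/2$.

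Write $A=\{a_1,\dots,a_n\}$ and fix $\eta\in(0,1)$. For each $k$, add a new vertex $a_k'$ and an auxiliary bond $(a_k,a_k')$, open with probability $1-\eta$. Let $W_k=W\cup\{a_1',\dots,a_k'\}$. For any $S\subset V$ with $Z(S,W)>0$, define
\[
Z_k=Z(S,W_k),\quad I=-\log Z_0,\quad c_k=\log\frac{Z_{k-1}}{Z_k},\quad h_k=P(a_k\to W\mid S\nto W).
\]
Since $\eta^kZ_0\le Z_k\le Z_{k-1}$, the $c_k$ are finite and nonnegative. We will prove that
\begin{equation}\label{eq:main}
\Phi:=\sum_{k=1}^n h_k^3c_k\le 252\,I .
\end{equation}
This gives $q^3\log(Z_0/Z_n)\le252\,I$. The theorem follows, because $Z_n\to Z(S,A\cup W)$ as $\eta\to0$.

We prove \eqref{eq:main} by induction on the number of bonds of $G$, for all $S$ at once. The auxiliary bonds are never removed. Suppose that no bond of $G$ goes from $S$ to $V\setminus S$. Then $h_k=0$ if $a_k\in S$, and $c_k=0$ if $a_k\notin S$. So $\Phi=0$.

Otherwise take a bond $b=(s,v)$ with $s\in S$ and $v\in V\setminus S$, and call $p\le1/2$ its probability. Quantities computed in $G-b$ will carry a superscript $0$ when the source set is $S$, and a superscript $1$ when it is $S\cup\{v\}$. Thus $Z_k=(1-p)Z_k^0+pZ_k^1$. Put
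\[
\beta=1-\frac{Z_0^1}{Z_0^0},\qquad \tp=P(b\text{ is open}\mid S\nto W)=\frac{p(1-\beta)}{1-p\beta}\le p .
\]
If $\beta=1$, then $\Phi=\Phi^0$ and $I\ge I^0$, and we are done. Assume that $\beta<1$. We compare $I$ and $\Phi$ with their averages over the state of $b$.

\smallskip
\emph{(i) The variation of $I$.} We have $I=I^0-\log(1-p\beta)$ and $I^1=I^0-\log(1-\beta)$. Hence
\begin{equation}\label{eq:entropy}
\begin{aligned}
I-(1-\tp)I^0-\tp I^1&=-\log(1-p\beta)+\frac{p(1-\beta)}{1-p\beta}\log(1-\beta)\\
&=\int_0^\beta\frac{p(1-p)}{(1-pu)^2}\log\frac1{1-u}\,du\ \ge\ \frac{p\beta^2}{4},
\end{aligned}
\end{equation}
where the second equality is checked by differentiating in $\beta$. This quantity is the relative entropy of the conditioned state of $b$ with respect to its original law.

\smallskip
\emph{(ii) The variation of $h_k$.} Conditioning on the state of $b$ gives
\begin{equation}\label{eq:hmean}
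h_k=(1-\tp)h_k^0+\tp h_k^1 .
\end{equation}
In $G-b$, the inequality $Z(S\cup\{v,a_k\},W)\le Z(S\cup\{a_k\},W)$ reads $(1-\beta)(1-h_k^1)\le 1-h_k^0$. So $h_k^0\le h_k^1+\beta$, and therefore
\begin{equation}\label{eq:hjump}
h_k\le h_k^1+\beta .
\end{equation}

\smallskip
\emph{(iii) The variation of $c_k$.} Define $r_k$ by $Z_k^1/Z_k^0=(1-\beta)(1-r_k)$. By Lemma \ref{lem:BHK}, applied to $G-b$ with the auxiliary bonds,
\[
0=r_0\le r_1\le\dots\le r_n<1 .
\]
Since $Z_k/Z_0=(1-\tp r_k)Z_k^0/Z_0^0$ and $Z_k^1/Z_0^1=(1-r_k)Z_k^0/Z_0^0$, we obtain
\begin{equation}\label{eq:c}
c_k=c_k^0+\int_{r_{k-1}}^{r_k}\frac{\tp\,dr}{1-\tp r},\qquad
c_k^1=c_k^0+\int_{r_{k-1}}^{r_k}\frac{dr}{1-r}.
\end{equation}

\smallskip
\emph{(iv) The variation of $\Phi$.} Insert \eqref{eq:c} in $\Phi-(1-\tp)\Phi^0-\tp\Phi^1$. The coefficient of $c_k^0$ is nonpositive, by \eqref{eq:hmean} and the convexity of $h\mapsto h^3$. Hence
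\begin{equation}\label{eq:Phi}
\Phi-(1-\tp)\Phi^0-\tp\Phi^1\le\tp\sum_{k=1}^n\int_{r_{k-1}}^{r_k}\Bigl(\frac{h_k^3}{1-\tp r}-\frac{(h_k^1)^3}{1-r}\Bigr)dr .
\end{equation}
As $\tp\le1/2$, we have $(1-\tp r)/(1-r)\ge1+r/2$ and $1/(1-\tp r)\le2$. So the integrand is at most twice the positive part of $h_k^3-(1+r/2)(h_k^1)^3$. By \eqref{eq:hjump}, $(h_k^1)^3\ge h_k^3-3\beta h_k^2$. Therefore
\[
h_k^3-\Bigl(1+\frac r2\Bigr)(h_k^1)^3\le\frac92\beta h_k^2-\frac r2h_k^3\le\min\Bigl\{\frac92\beta,\ \frac{54\beta^3}{r^2}\Bigr\},
\]
the second bound in the minimum being the maximum over $h_k\ge0$. This minimum does not depend on $k$. Splitting at $r=4\beta$, we see that its integral over $(0,\infty)$ is at most $(18+27/2)\beta^2$. Since the intervals $(r_{k-1},r_k)$ are disjoint, the right side of \eqref{eq:Phi} is at most $63\,p\beta^2$.

\smallskip
Combining this with the induction hypothesis and \eqref{eq:entropy}, we get
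\[
\Phi\le252\bigl((1-\tp)I^0+\tp I^1\bigr)+63\,p\beta^2\le252\,I .\qedhere
\]
\end{proof}

We now transfer the inequality to the epidemic, in a form that allows conditioning.

\begin{definition}\label{def:local}
A \emph{local model} on a finite set $\Lambda\subset\Z^d$ is a family of independent sets $\cN(x)$ of neighbors of $x$, with $\cN(x)=\emptyset$ for $x\notin\Lambda$. Each site of $\Lambda$ is either \emph{free}, in which case $\cN(x)$ has the law defined in Section \ref{sec:model}, or \emph{frozen}, in which case $\cN(x)$ is deterministic.
\end{definition}

\begin{corollary}\label{cor:gluing}
In every local model, for all finite sets $S,A,W\subset\Z^d$,
\begin{equation}\label{eq:gluing}
P(S\nto W)\le2\max_{a\in A}P(a\nto W)+P(S\nto A)^{1/2017},
\end{equation}
where the maximum over the empty set is $0$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:gluing}]
First let the bonds be independent. If $P(S\nto W)$ exceeds the first term on the right, Theorem \ref{th:gluing} applies with $q=1/2$. It gives $P(S\nto A)\ge P(S\nto W)^{2017}$, as required.

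Next suppose that $T_o$ takes finitely many finite values $t_1<\dots<t_n$, and put $t_0=0$. Attach to each free site $x=x^0$ new vertices $x^1,\dots,x^n$. Replace the bonds leaving $x$ by the following independent bonds, for $1\le k\le n$:
\begin{itemize}
\item $(x^{k-1},x^k)$, open with probability $P(T_o\ge t_k\mid T_o\ge t_{k-1})$;
\item $(x^k,y)$ for $y\sim x$, open with probability $1-e^{-\lambda(t_k-t_{k-1})}$.
\end{itemize}
The last new vertex reached from $x$ is $x^k$ with probability $P(T_o=t_k)$. Given this, the neighbors of $x$ are reached through these bonds independently, with probability $1-e^{-\lambda t_k}$. They therefore form a set with the law of $\cN(x)$, and we are back to the first case.

In general, approximate $T_o$ by $\min(j,\lfloor jT_o\rfloor/j)$. The law of $\cN(x)$ converges as $j\to\infty$, and \eqref{eq:gluing} passes to the limit.
\end{proof}

Theorem \ref{th:critical} is deduced from Corollary \ref{cor:gluing} in Appendix \ref{sec:app}. That deduction uses nothing from the rest of this section or from Section \ref{sec:shape}.

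\subsection{The supercritical phase}\label{subsec:super}

Here and in Section \ref{sec:shape} we assume that $\lambda>\lambda_c$. The letters $c,C$ denote positive constants that depend only on $d$, $\lambda$ and the law of $T_o$, and may change from line to line. We use three results of \citet{ACS}.

\begin{enumerate}
\item[(A1)] (Proposition 2.1.) $\theta^{\rm in}:=P(\infty\to o)>0$.
\item[(A2)] (Lemma 3.10.) For all $x,y$ and $k\ge1$, the following event has probability at most $Ce^{-ck}$: $x\to\partial B_x(k)$, $\partial B_y(k)\to y$, and no open path from $x$ to $y$ has at most $C(\|x-y\|+k^d)$ bonds.
\item[(A3)] (Theorem 4.12, Lemma 4.13 and Proposition 4.16.) There is a norm $\mu$ on $\R^d$ such that, for all $x\in\Z^d$, $(\tau(o,nx)/n-\mu(x))\mathbf 1_{\{o\to nx\}}\to0$ almost surely.
\end{enumerate}
In that paper (A2) is stated for $k$ a multiple of a fixed integer, and as a bound on a conditional probability. The form above follows by rounding $k$ down.

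Given a constant $C_1\ge1$, let $\cB_k(x,y)$ be the event that $x\to\partial B_x(k)$, that $\partial B_y(k)\to y$, and that there is no open path from $x$ to $y$ whose number of bonds and passage time are both at most $C_1(\|x-y\|+k^d)$.

\begin{lemma}\label{lem:super}
For a suitable $C_1$, we have $P(\cB_k(x,y))\le Ce^{-ck}$ for all $x,y$ and $k\ge1$. Almost surely, $x\to\infty$ and $\infty\to y$ imply $x\to y$. Moreover $P(x\to y)\ge\theta(\lambda)\theta^{\rm in}>0$ for all $x,y$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:super}]
Condition on the durations and on the set of open bonds. The passage times of the open bonds are then independent, and stochastically smaller than exponential variables of parameter $\lambda$. So a given self-avoiding open path with at most $N$ bonds has passage time larger than $CN$ with conditional probability at most $e^{-N}$. With (A2), this gives the first assertion. The second follows by letting $k\to\infty$. The third follows from the second, (A1) and the FKG inequality.
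\end{proof}

\section{The shape theorem}\label{sec:shape}

Let $g(x)$ be a median of $\tau(o,x)$ given $o\to x$, and let $\psi(s)=\sqrt{s\log s}$ for $s\ge2$. We first show that $\tau(o,x)$ is close to $g(x)$, and then that $g(x)$ is close to $\mu(x)$.

\subsection{Truncated travel times}\label{subsec:trunc}

Let $n$ be large and $\|x\|\le n$. Put
\[
\ell=\lceil(\log n)^3\rceil,\qquad \nu=(2\ell+1)^d,\qquad L=4C_1\nu .
\]
Give the bond $(y,z)$ the \emph{weight} $\min(e(y,z),L)$ if it is open, and the weight $L$ if it is closed. Let $\tau_n(y,z)$ be the least weight of a path from $y$ to $z$ contained in $B(n^2)$, open or not. Let $X=\tau_n(o,x)$, and let $\pi$ be a self-avoiding path that achieves it.

Call $y$ \emph{out-rich} if $y\to\partial B_y(\ell)$, and \emph{in-rich} if $\partial B_y(\ell)\to y$. A self-avoiding path with $\nu$ bonds does not fit in a cube of radius $\ell$. So if it is open, its first site is out-rich and its last site is in-rich. Let $\cG_n$ be the event that the following four properties hold.
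\begin{enumerate}
\item[(G1)] No event $\cB_\ell(y,z)$ with $y,z\in B(n^2)$ occurs.
\item[(G2)] Along every self-avoiding path from $o$ with $k\ge n$ bonds, the variables $\min(e(y,z),1)$ add up to at least $c_1k$.
\item[(G3)] $e(y,z)<L$ for all $y\in B(n^2)$ and $z\sim y$.
\item[(G4)] Every $y\in B(n^2)$ is within $l^1$ distance $3\ell^2$ of an out-rich site and of an in-rich site.
\end{enumerate}
If $c_1>0$ is small enough, then for large $n$
\begin{equation}\label{eq:Gn}
P(\cG_n^c)\le e^{-c(\log n)^3}.
\end{equation}
Indeed, (G1) is handled by Lemma \ref{lem:super} and (G3) by the exponential tail. For (G2), a Chernoff bound gives a failure probability of at most $(4d)^{-k}$ for each of the at most $(2d)^k$ paths. For (G4), the sites $y+3i\ell{\rm e}_1$, $0\le i<\ell$, are out-rich independently with probability at least $\theta(\lambda)$, and in-rich independently with probability at least $\theta^{\rm in}$.

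\begin{lemma}\label{lem:geodesic}
There is a constant $C_2$ such that, for large $n$, the following holds on $\cG_n$.

(i) The path $\pi$ has at most $C_2n$ bonds. Its closed bonds are among its first or its last $C\ell^2\nu$ bonds.

(ii) If $o\to x$, then $|\tau(o,x)-X|\le\nu L$ and $\tau(o,x)\le Cn$, and $\tau(o,x)$ is achieved by an open path with at most $C_2n$ bonds.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:geodesic}]
Let $y,z$ be within distance $n^{3/2}$ of $o$. Go from $y$ to a nearby out-rich site, then by (G1) to an in-rich site near $z$, and then to $z$. For large $n$ this path stays in $B(n^2)$, so
\begin{equation}\label{eq:upper}
\tau_n(y,z)\le C_1\|y-z\|+C\ell^2L .
\end{equation}
In particular we can choose $C_2\ge1$ such that $X+\nu L<c_1C_2n$. By (G2), $\pi$ has at most $C_2n$ bonds.

We claim that no closed bond of $\pi$ lies between an out-rich site of $\pi$ and a later in-rich one. Suppose that $b$ is such a bond. Let $y$ be the last out-rich site before $b$ and $z$ the first in-rich site after $b$, the endpoints of $b$ being allowed. By this choice, every open stretch of $\pi$ between $y$ and $z$ has at most $\nu$ bonds. If there are $j\ge1$ closed bonds between $y$ and $z$, then $\|y-z\|\le j+(j+1)\nu\le3j\nu$. By (G1), some path from $y$ to $z$ in $B(n^2)$ has weight at most $C_1(3j\nu+\ell^d)<jL$. This contradicts the optimality of $\pi$.

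Consider the part of $\pi$ up to its first out-rich site, or all of $\pi$ if it has none. It contains no open stretch of $\nu$ bonds. So if it has $j$ closed bonds, it has at most $(j+1)\nu$ bonds. By \eqref{eq:upper}, $jL\le(j+1)L/4+C\ell^2L$, whence $j\le C\ell^2$. The same holds for the part of $\pi$ after its last in-rich site. By the claim, these two parts contain all the closed bonds. This proves (i).

Assume that $o\to x$. If some open path from $o$ to $x$ has at most $\nu$ bonds, then $\tau(o,x)$ and $X$ both lie in $[0,\nu L]$ by (G3). If not, $o$ is out-rich and $x$ is in-rich. Then $\pi$ is open by the claim, and $\tau(o,x)\le X$ by (G3). In both cases $\tau(o,x)<c_1C_2n$. By (G2), $\tau(o,x)$ is thus achieved by a path with at most $C_2n$ bonds. This path lies in $B(n^2)$, so $X\le\tau(o,x)$, and (ii) follows.
\end{proof}

\subsection{Concentration}\label{subsec:conc}

The variable $X$ is a function of the independent vectors $\omega_v=(T_v,(e(v,u))_{u\sim v})$, $v\in B(n^2)$. Let $X^{(v)}$ be its value after $\omega_v$ is replaced by an independent copy, and put
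\[
\cV=\sum_vE\bigl((X^{(v)}-X)_+^2\bigm|\omega\bigr).
\]
We have $X^{(v)}-X\le L$, because $\pi$ uses at most one bond leaving $v$. Under this condition, Theorems 2 and 4 of \citet{BBLM}, applied to $-X$, give for all $q\ge2$
\begin{equation}\label{eq:BBLM}
\|X-EX\|_{L^q}\le C\Bigl(\sqrt{q\|\cV\|_{L^{q/2}}}+qL\Bigr),
\end{equation}
with a universal constant.

\begin{lemma}\label{lem:V}
For large $n$, $P(\cV>Cn)\le e^{-c(\log n)^3}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:V}]
Let $\cB_k(v)$ be the union of the events $\cB_k(y,z)$ over $y,z\in B_v(k+1)$. Let $Y_{k,v}$ be its conditional probability given $(\omega_u)_{u\ne v}$. Then $0\le Y_{k,v}\le1$ and $EY_{k,v}\le Ce^{-ck}$. Moreover $Y_{k,v}$ depends only on the sites within distance $Ck^d$ of $v$.

We work on $\cG_n$. Only the sites of $\pi$ contribute to $\cV$. Let $(v,u)$ be a bond of $\pi$ that is preceded and followed in $\pi$ by $\nu$ open bonds. By Lemma \ref{lem:geodesic}(i), this excludes at most $C\ell^2\nu$ sites $v$ of $\pi$. For $1\le k\le\ell$, let $y$ be the last site of $\pi$ in $\partial B_v(k)$ before $v$, and $z$ the first one in $\partial B_u(k)$ after $u$. The pieces of $\pi$ from $y$ to $v$ and from $u$ to $z$ remain open when $\omega_v$ is resampled. So in the new configuration $y\to\partial B_y(k)$ and $\partial B_z(k)\to z$. If $\cB_k(v)$ does not occur in that configuration, we can join $y$ to $z$ by a detour, and $X^{(v)}-X\le Ck^d$. Use the least such $k$ if there is one, and the bound $L\le C\ell^d$ if there is none. This gives
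\[
E\bigl((X^{(v)}-X)_+^2\bigm|\omega\bigr)\le C+C\sum_{k=1}^\ell k^{2d}Y_{k,v}.
\]
Hence, on $\cG_n$,
\begin{equation}\label{eq:V}
\cV\le C\ell^2\nu L^2+Cn+C\sum_{k=1}^\ell k^{2d}\sum_{v\in\pi}Y_{k,v}.
\end{equation}

Fix $k\le\ell$, and put $M=k^{d^2+2d+2}$ and $N=\lceil C_2n/M\rceil+1$. For large $n$ we have $\sqrt n\le N\le Cn/M$. Take a path from $o$ with at most $C_2n$ bonds, and round every $M$-th site to a point of $M\Z^d$. We see that the path is contained in a set $\Gamma=\bigcup_{i<N}B_{z_i}(2M)$, where $z_0=o$, $z_i\in M\Z^d$ and $\|z_{i+1}-z_i\|_\infty\le3M$. There are at most $7^{dN}$ such sets, and each has at most $N(5M)^d$ sites.

Split $\Z^d$ into $\chi\le Ck^{d^2}$ residue classes, within each of which the $Y_{k,v}$ are independent. By H\"older's inequality and the bound $e^y\le1+2y$ on $[0,1]$,
\[
E\exp\Bigl(\frac1\chi\sum_{v\in\Gamma}Y_{k,v}\Bigr)\le\prod_{v\in\Gamma}\bigl(Ee^{Y_{k,v}}\bigr)^{1/\chi}\le\exp\bigl(CNM^de^{-ck}\bigr)\le e^{CN}.
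\]
So, outside an event of probability $e^{-N}$, all the sets $\Gamma$ satisfy
\[
\sum_{v\in\Gamma}Y_{k,v}\le C\chi N\le Cnk^{-2d-2}.
\]
We insert this in \eqref{eq:V} for each $k\le\ell$, and conclude with \eqref{eq:Gn}.
\end{proof}

\begin{proposition}\label{prop:conc}
For all $n\ge2$ and $\|x\|\le n$,
\[
P\bigl(o\to x,\ |\tau(o,x)-g(x)|>C\psi(n)\bigr)\le Cn^{-2d}.
\]
Moreover $c\|x\|\le g(x)\le C\|x\|$ for all $x$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:conc}]
It is enough to treat large $n$. Take $q=2d\log n$. Since $\cV\le|B(n^2)|L^2$, Lemma \ref{lem:V} gives $\|\cV\|_{L^{q/2}}\le Cn$. By \eqref{eq:BBLM} and Markov's inequality,
\[
P(|X-EX|>C\psi(n))\le e^{-q}=n^{-2d}.
\]
With Lemma \ref{lem:geodesic}(ii) and \eqref{eq:Gn}, this proves the first assertion with $EX$ in place of $g(x)$. As $P(o\to x)\ge c$, it follows that $|g(x)-EX|\le C\psi(n)$, and the first assertion is proved.

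Now take $n=\|x\|$. On $\cG_n\cap\{o\to x\}$ we have $c_1n\le\tau(o,x)\le Cn$. This bounds $g(x)$ for large $\|x\|$. The finitely many other sites only affect the constants.
\end{proof}

\subsection{Comparison with $\mu$}\label{subsec:mu}

\begin{lemma}\label{lem:almost}
Let $n\ge2$ and $\|x\|,\|y\|\le n$. Then

(i) $g(x+y)\le g(x)+g(y)+C\psi(n)$;

(ii) there is $z\in\Z^d$ such that $\max\{g(z),g(x-z)\}\le g(x)/2+C\psi(n)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:almost}]
We may assume that $n$ is large. By Lemma \ref{lem:super} and the FKG inequality, the event $\{o\to x,\ x\to x+y\}$ has probability at least $c$. By Proposition \ref{prop:conc}, it contains a configuration in which $\tau(o,x)$, $\tau(x,x+y)$ and $\tau(o,x+y)$ are all within $C\psi(n)$ of their medians. The triangle inequality for $\tau$ gives (i).

In the same way, a union bound shows that $\cG_n\cap\{o\to x\}$ contains a configuration with the following property: for all $\|z\|\le C_2n$, each of $\tau(o,z)$ and $\tau(z,x)$ is either infinite or within $C\psi(n)$ of its median. By Lemma \ref{lem:geodesic}(ii) and (G3), an optimal open path from $o$ to $x$ contains a site $z$ with $\|z\|\le C_2n$ and $\max\{\tau(o,z),\tau(z,x)\}\le\tau(o,x)/2+L$. This gives (ii).
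\end{proof}

\begin{proposition}\label{prop:mu}
For $\|x\|\ge2$, we have $|g(x)-\mu(x)|\le C\psi(\|x\|)$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:mu}]
By (A3) and Lemma \ref{lem:super}, $2^{-k}g(2^kx)\to\mu(x)$. Applying Lemma \ref{lem:almost}(i) repeatedly, we get
\begin{equation}\label{eq:lower}
\mu(x)\le g(x)+C\sum_{k\ge0}2^{-k}\psi(2^k\|x\|)\le g(x)+C\psi(\|x\|).
\end{equation}

For the other bound, let $\cK(s)$ be the convex hull of $\{x\in\Z^d:g(x)\le s\}$. By Lemma \ref{lem:almost}(ii) and the linear bounds on $g$, there is $C_3$ such that $\cK(2s)\subset2\cK(s+C_3\psi(s))$ for large $s$. Put $\phi(s)=s+4C_3\psi(s)$. As $s\to\infty$,
\[
\tfrac12\phi(2s)+C_3\psi\bigl(\tfrac12\phi(2s)\bigr)=s+\bigl(2\sqrt2+1+o(1)\bigr)C_3\psi(s),
\]
and $2\sqrt2+1<4$. Hence $\cK(\phi(2s))\subset2\cK(\phi(s))$ for large $s$. By iteration,
\begin{equation}\label{eq:hull}
\cK(2^ks)\subset2^k\cK(\phi(s))\quad\text{for all }k\ge0 .
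\end{equation}

Fix a power of two $M\ge4(d+1)$. Let $\mu(x)$ be large, and put $s=(\mu(x)+1)/M$. For large $k$ we have $g(2^kx)\le2^kMs$, so $x\in M\cK(\phi(s))$ by \eqref{eq:hull}. By Carath\'eodory's theorem,
\[
x=\sum_{i=0}^d\alpha_ix_i,\qquad \alpha_i\ge0,\quad\sum_{i=0}^d\alpha_i=M,\quad x_i\in\Z^d,\quad g(x_i)\le\phi(s).
\]
By \eqref{eq:lower}, both $g(x_i)$ and $\mu(x_i)$ are at most $s'=s+C\psi(s)$. The site $y=x-\sum_i\lfloor\alpha_i\rfloor x_i$ satisfies
\[
\mu(y)\le s'\sum_i(\alpha_i-\lfloor\alpha_i\rfloor)\le(d+1)s'\le\mu(x)/2 .
\]
At most $M$ applications of Lemma \ref{lem:almost}(i) give
\[
g(x)\le s'\sum_i\lfloor\alpha_i\rfloor+g(y)+C\psi(s)\le Ms'-\mu(y)+g(y)+C\psi(s).
\]
Thus $g(x)-\mu(x)\le g(y)-\mu(y)+C\psi(\mu(x))$, with $\mu(y)\le\mu(x)/2$. We repeat this step until the norm falls below a constant. The errors are bounded by a geometric series, whose sum is at most $C\psi(\mu(x))$.
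\end{proof}

\subsection{Asymptotic shape for the epidemic}\label{subsec:final}

\begin{proof}[Proof of Theorem \ref{th:shape}]
By Theorem \ref{th:critical}, $\lambda>\lambda_c$. By Propositions \ref{prop:conc} and \ref{prop:mu} and the Borel--Cantelli lemma, there is a constant $C_4$ such that, almost surely,
\begin{equation}\label{eq:as}
|\tau(o,x)-\mu(x)|\le C_4\psi(\mu(x))\quad\text{for all but finitely many }x\in C_o .
\end{equation}
We take $K=3C_4$.

\emph{(i)} Any finite subset of $C_o$ is contained in both $\Xi_t\cup\Upsilon_t$ and $tD$ for large $t$. So we may ignore the exceptions in \eqref{eq:as}. If $x\in C_o$ and $\mu(x)\le t-K\psi(t)$, then $\tau(o,x)\le t$. If $\tau(o,x)\le t$ and $t$ is large, then $\mu(x)\le2t$, and hence $\mu(x)\le t+C_4\psi(2t)\le t+K\psi(t)$.

\emph{(ii)} Let $1/2\le a\le1$ and $E(T_o^{d/a})<\infty$. Then $\sum_xP(T_x>\eta\mu(x)^a)<\infty$ for every $\eta>0$. So almost surely all the $T_x$ are finite and $T_x=o(\mu(x)^a)$ as $\|x\|\to\infty$. For large $t$, uniformly in $x\in\Upsilon_t$, we have $\mu(x)\le2t$ and
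\[
t<\tau(o,x)+T_x\le\mu(x)+C_4\psi(2t)+o(t^a).
\]
Together with (i), this proves \eqref{eq:layer} when $a>1/2$, and the last assertion of (ii) when $a=1/2$.

\emph{(iii)} Fix $\kappa>1$ with $(\kappa-1)/(\kappa+2)\ge\eps$, and let $f(x)=P(T_o>\kappa\mu(x)^a)$. By Lemma \ref{lem:super}, almost surely on survival $C_o$ contains $\{x:\infty\to x\}$. By the ergodic theorem this set has density $\theta^{\rm in}>0$, so $|\{x\in C_o:\mu(x)<u\}|\ge cu^d$ for all large $u$. Integrating this bound against the law of $(T_o/\kappa)^{1/a}$ gives $\sum_{x\in C_o}f(x)=\infty$.

Now explore $C_o$ in breadth-first order, revealing $\omega_x$ when the turn of $x$ comes. The next site $x$ is determined by what has been revealed so far, and $T_x$ is independent of that information. By L\'evy's conditional Borel--Cantelli lemma, almost surely on survival, infinitely many $x\in C_o$ satisfy $T_x>\kappa\mu(x)^a$. Such a site belongs to $\Upsilon_t$ at time $t=\tau(o,x)+\kappa\mu(x)^a$. If $\mu(x)$ is large, \eqref{eq:as} gives $t\le(\kappa+2)\mu(x)$ and
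\[
t-\mu(x)\ge(\kappa-1)\mu(x)^a\ge\frac{\kappa-1}{\kappa+2}\,t^a\ge\eps t^a .\qedhere
\]
\end{proof}

\appendix
\section{Dynamic renormalization}\label{sec:app}

This appendix contains the proof of Theorem \ref{th:critical}. We fix $\lambda$ with $\theta(\lambda)>0$, and show that $\theta(\lambda')>0$ for some $\lambda'<\lambda$. Since $\theta$ is nondecreasing, this is enough. The argument follows the scheme of \citet{KN}, with Corollary \ref{cor:gluing} in the role of \eqref{eq:KN}. It only requires $d\ge2$.

If $T_o=\infty$ almost surely, all bonds are open for every rate, and there is nothing to prove. We may thus assume that $\rho_0=P(\cN(o)=\emptyset)>0$. Free sites always have rate $\lambda$. For $U\subset\Z^d$ we put $U^k=\bigcup_{x\in U}B_x(k)$.

The first lemma extends a likely connection to a new target without sprinkling. It is important that $\delta$ does not depend on $m$.

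\begin{lemma}\label{lem:target}
For every $\eps>0$ there is $\delta=\delta(\eps)\in(0,1)$, and for every $m\ge1$ there is $R=R(\eps,m)$, with the following property. Consider a local model and finite sets $S,U,W$ such that the sites of $U^R$ are free and $S\cap U^R=\emptyset$. If
\[
P(S\to U)\ge1-\delta\quad\text{and}\quad P(B_x(m)\to W)\ge1-\delta\ \text{ for all }x\in U^R,
\]
then $P(S\to W)\ge1-\eps$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:target}]
Call a cube of radius $m$ a \emph{seed} if all the bonds starting in it are open. For a cube of free sites this has a probability $\rho>0$. Given $\delta$, put
\[
n=\lceil\rho^{-1}\log(1/\delta)\rceil,\qquad N=n(8m+1)^d,\qquad R=m+\lceil\rho_0^{-N}/\delta\rceil .
\]

For $1\le k\le R$, let $Y_k$ be the set of sites of $U^k$ reached from $S$ by an open path whose other sites lie outside $U^k$. It is independent of $(\cN(x))_{x\in U^k}$. It is disjoint from $U^{k-1}$, and it is nonempty if $S\to U$. If $\cN(x)=\emptyset$ for all $x\in Y_k$, then $Y_l=\emptyset$ for all $l<k$. So the events
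\[
\{0<|Y_k|\le N\text{ and }\cN(x)=\emptyset\text{ for all }x\in Y_k\},\qquad 1\le k\le R,
\]
are disjoint, and $\sum_kP(0<|Y_k|\le N)\le\rho_0^{-N}$. We can therefore fix $k\in(m,R]$ such that $P(|Y_k|\le N)\le2\delta$.

Let $\xi=(\cN(x))_{x\in U^k}$ and
\[
A_\xi=\{a\in U^k:P(a\nto W\mid\xi)\le\sqrt\delta\}.
\]
Call a cube $Q\subset U^k$ of radius $m$ \emph{weak} if $P(Q\nto W\mid\xi)>\sqrt\delta$. This is a decreasing event, and it has probability at most $\sqrt\delta$ by Markov's inequality. By the FKG inequality, $Q$ is a weak seed with probability at most $\rho\sqrt\delta$. A seed that is not weak is contained in $A_\xi$.

Since $k\ge m$, each site of $U^k$ lies in a cube of radius $m$ contained in $U^k$. When $|Y_k|>N$, we can select $n$ disjoint such cubes that meet $Y_k$, by a rule that depends only on $Y_k$. Given $Y_k$, the probability that none of them is a seed is $(1-\rho)^n\le\delta$. The probability that one of them is a weak seed is at most $n\rho\sqrt\delta$. Hence
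\[
P(S\nto A_\xi)\le\delta':=3\delta+\bigl(1+\log(1/\delta)\bigr)\sqrt\delta .
\]
Given $\xi$, we have a local model in which $U^k$ is frozen. We apply Corollary \ref{cor:gluing} to it with $A=A_\xi$, and average over $\xi$. By Jensen's inequality,
\[
P(S\nto W)\le2\sqrt\delta+(\delta')^{1/2017}.
\]
This bound does not involve $m$, and it is at most $\eps$ if $\delta$ is small.
\end{proof}

In what follows, a \emph{rectangle} is a product of $d$ finite intervals of $\Z$.

\begin{lemma}\label{lem:corridor}
For all $\eps>0$ and $k\ge1$ there is $m\ge1$ such that the following holds for all large integers $s$. If $\|y-z\|\le ks$ and $O$ is a rectangle containing $B_y(3s)\cup B_z(3s)$, then
\[
P\bigl(B_y(m)\to B_z(3s)\text{ within }O\bigr)\ge1-\eps .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:corridor}]
The set $\partial B(s)$ is the union of $d2^d$ \emph{facets}, each obtained from a face by prescribing the signs of the other coordinates, zero being allowed. By symmetry and the FKG inequality, for $s>m$ every facet $U$ satisfies
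\begin{equation}\label{eq:facet}
P\bigl(B(m)\to U\text{ within }B(s)\bigr)\ge1-P(B(m)\nto\infty)^{1/(d2^d)} .
\end{equation}
Since $\theta(\lambda)>0$, the right side tends to $1$ as $m\to\infty$, by ergodicity.

We prove the following statement by induction on $j\ge0$. For every $\eps>0$ there are $m\ge1$ and $R\ge0$ such that, for all large $s$, all sites $z_0,\dots,z_j$ with increments of the form $\pm s{\rm e}_l$, and all $y\in B_{z_0}(2s-R)$,
\begin{equation}\label{eq:chain}
P\Bigl(B_y(m)\to B_{z_j}(2s)\text{ within }\bigcup_{i=0}^jB_{z_i}(3s)\Bigr)\ge1-\eps .
\end{equation}
For $j=0$ this is trivial. For $j\ge1$, let $\delta=\delta(\eps)$, and let $m',R'$ be given by the statement for $j-1$ and $\delta$. Put $R''=R(\eps,m')$ and $R=R'+R''$. Choose $m$ so that the right side of \eqref{eq:facet} is at least $1-\delta$.

Let $s>m+R$ be large and $y\in B_{z_0}(2s-R)$. On the face of $B_y(s)$ in the direction $z_1-z_0$, take a facet $U$ on which each of the other coordinates moves from that of $y$ in the direction of that of $z_0$. Then $U\subset B_{z_1}(2s-R)$, so $U^{R''}\subset B_{z_1}(2s-R')$. Also $U^{R''}$ is disjoint from $B_y(m)$, and $B_y(s)\subset B_{z_0}(3s)$. Apply Lemma \ref{lem:target} with $S=B_y(m)$, $W=B_{z_j}(2s)$ and cubes of radius $m'$, in the local model on $\bigcup_iB_{z_i}(3s)$ with all sites free. This gives \eqref{eq:chain}.

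To conclude, start from $z_0=y$ and make $j\le k$ steps of length $s$ towards $z$, staying in the rectangle spanned by $y$ and $z$, until $\|z_j-z\|_\infty<s$. Then $B_{z_j}(2s)\subset B_z(3s)$, and all the cubes $B_{z_i}(3s)$ lie in $O$. We take the largest of the values of $m$ obtained for $j\le k$.
\end{proof}

\begin{corollary}\label{cor:push}
Let $\eps>0$ and $k\ge1$. The following holds for all large $s$. In a local model, let $O$ be a rectangle of free sites, disjoint from a finite set $S$, with $l^1$ diameter at most $ks$. Suppose that $U^{4s}\cup B_z(3s)\subset O$. If $P(S\to U)\ge1-\delta(\eps)$, then $P(S\to B_z(3s))\ge1-\eps$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:push}]
Take $m$ from Lemma \ref{lem:corridor}, with $\delta(\eps)$ in place of $\eps$, and let $s\ge R=R(\eps,m)$ be large. Every $x\in U^R$ satisfies $B_x(3s)\subset O$. So Lemma \ref{lem:target} applies with $W=B_z(3s)$.
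\end{proof}

\begin{proof}[Proof of Theorem \ref{th:critical}]
\emph{(i) Parameters.} Fix $\eps>0$ such that oriented site percolation on $\Z_+^2$ with density $1-5\eps$ has an infinite path from the origin with positive probability. Put $\delta_1=\delta(\eps)$ and $\delta_2=\delta(\delta_1)$. Choose an integer $J\ge1$ with $(1-\delta_2)^J\le\eps$. Take $s$ large enough for Lemma \ref{lem:corridor} and Corollary \ref{cor:push} to hold with $k=50dJ$, both for $\eps$ and for $\delta_1$. Put $r=5Js$.

For $v\in\Z_+^2$, let $c_v=10r(v_1{\rm e}_1+v_2{\rm e}_2)$, $Q_v=B_{c_v}(3r)$ and $M_v=B_{c_v}(r)$. For $i\in\{1,2\}$, let
\[
\Pi_{v,i}(\alpha,\beta,\gamma)=c_v+\{x\in\Z^d:\alpha<x_i\le\beta,\ |x_l|\le\gamma\text{ for }l\ne i\},
\]
\[
\Delta_{v,i}=\Pi_{v,i}(3r,13r,3r),\qquad H^j_{v,i}=\Pi_{v,i}(3r,3r+5js,2r)\quad(0\le j\le3J).
\]
The rectangle $\Delta_{v,i}$ consists of $Q_{v+{\rm e}_i}$ and of the \emph{corridor} that joins it to $Q_v$. The cubes $Q_v$ and the corridors are pairwise disjoint. The sets $H^j_{v,i}$ are thinner than the corridor and grow into it from $Q_v$. For $j\ge1$, let $F^j_{v,i}$ be the layer of $H^j_{v,i}$ farthest from $Q_v$. The source set is $S=Q_{(0,0)}$.

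\smallskip
\emph{(ii) The exploration.} Suppose that the values of $\cN$ are known on a finite set $\Lambda$. Consider the local model on $\Lambda\cup\Delta_{v,i}$ in which $\Lambda$ is frozen at these values and the other sites are free. We call $(v,i)$ \emph{promising for $\Lambda$} if $P(S\to M_{v+{\rm e}_i})\ge1-\delta_1$ in this model.

We go through the sites $w\in\Z_+^2$ in order of increasing $w_1+w_2$. We \emph{examine} $w$ if it is the origin, or if $w=v+{\rm e}_{i'}$ for some site $v$ already declared good; in that case we pick one such $v$. The examination has two stages.
\begin{itemize}
\item If $w$ is the origin, reveal $\cN$ on $Q_w$. Otherwise reveal it on what remains of $\Delta_{v,i'}$. Let $\Lambda_0$ be the set of all the sites revealed at this point.
\item For $i=1$ and $i=2$ separately, reveal $\cN$ on $H^j_{w,i}$ for $j=0,1,\dots,J$. Stop as soon as $(w,i)$ is promising for $\Lambda_0\cup H^j_{w,i}$.
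\end{itemize}
We declare $w$ \emph{good} if both $(w,1)$ and $(w,2)$ have become promising.

Just before $w$ is examined, no site of $Q_w\cup\Delta_{w,1}\cup\Delta_{w,2}$ has been revealed. If $w$ is not the origin, no site of $\Delta_{v,i'}$ has been revealed since $(v,i')$ was found promising. So, conditionally on the history,
\begin{equation}\label{eq:invariant}
P(S\to M_w\text{ within }\Lambda_0)\ge1-\delta_1 .
\end{equation}

\smallskip
\emph{(iii) An examined site is good with conditional probability at least $1-4\eps$.} In this step all probabilities are conditional on the history before the examination of $w$. We fix $i$ and drop the indices $w,i$ from $H^j$, $F^j$ and $\Pi$.

Let $z=c_w+5r{\rm e}_i$ and $O=\Pi(-2r,6r,2r)\subset Q_w\cup H^{3J}$. We have
\begin{equation}\label{eq:far}
P\bigl(S\to B_z(3s)\text{ within }\Lambda_0\cup H^{3J}\bigr)\ge1-\eps .
\end{equation}
If $w$ is not the origin, this follows from \eqref{eq:invariant} and Corollary \ref{cor:push} with $U=M_w$. If it is, this follows from Lemma \ref{lem:corridor} with $y=o$.

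For $1\le j\le J$, let $G_j=\{S\to F^j\text{ within }\Lambda_0\cup H^j\}$. The set $H^{3J}\setminus H^j$ contains $B_z(3s)$. All its neighbors lie in the corridor, which does not meet $\Lambda_0$. So a path as in \eqref{eq:far} first enters this set from $F^j$, and
\begin{equation}\label{eq:allG}
P(G_1\cap\dots\cap G_J)\ge1-\eps .
\end{equation}

For $0\le j\le J$, let $\mathcal F_j$ be generated by the values of $\cN$ on $\Lambda_0\cup H^j$. Note that $G_j\in\mathcal F_j$ for $j\ge1$. Suppose that $j<J$ and $P(G_{j+1}\mid\mathcal F_j)\ge1-\delta_2$. Apply Corollary \ref{cor:push}, with $\delta_1$ in place of $\eps$, to
\[
O=\Pi(3r+5js,13r,3r),\qquad U=F^{j+1},\qquad z=c_{w+{\rm e}_i}.
\]
It shows that $(w,i)$ is promising for $\Lambda_0\cup H^j$. In other words, as long as $(w,i)$ is not promising, the next event $G_{j+1}$ has conditional probability less than $1-\delta_2$. Hence the probability that $G_1,\dots,G_J$ all occur while $(w,i)$ never becomes promising is at most $(1-\delta_2)^J\le\eps$. With \eqref{eq:allG}, direction $i$ fails with probability at most $2\eps$. There are two directions, which proves the bound.

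\smallskip
\emph{(iv) Lowering the rate.} The bound of (iii) holds for every possible history, because the frozen values in Corollary \ref{cor:push} are arbitrary. Given the history, the outcome of an examination depends on at most $n_0$ unrevealed sites, where $n_0$ depends only on $r$ and $d$. The law of $\cN(o)$ is continuous in the rate. Choose $\lambda'<\lambda$ such that its laws at rates $\lambda$ and $\lambda'$ are within total variation distance $\eps/n_0$.

Run the same exploration on a configuration of rate $\lambda'$, still defining ``promising'' with the rate $\lambda$. Each examined site is then good with conditional probability at least $1-5\eps$. Call a site of $\Z_+^2$ open if it is good or is never examined. The open sites dominate independent site percolation of density $1-5\eps$. By induction along the path, an open oriented path from the origin consists of good sites. So with positive probability there are infinitely many good sites.

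If $w$ is good, then $(w,1)$ is promising for some revealed set, and so the revealed open bonds already lead from $S$ to $\Delta_{w,1}$. Infinitely many good sites therefore imply $S\to\infty$. Since $S$ is finite, $\theta(\lambda')>0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem[Alexander(1997)]{Ale}
K.~S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} \textbf{25}, 30--55 (1997).

\bibitem[Andjel et~al.(2015)]{ACS}
E.~D. Andjel, N.~Chabot and E.~Saada. A shape theorem for an epidemic model in dimension $d\ge3$. \emph{ALEA Lat. Am. J. Probab. Math. Stat.} \textbf{12} (2015). arXiv:1110.0801.

\bibitem[van~den Berg et~al.(2006)]{BHK}
J.~van~den Berg, O.~H\"aggstr\"om and J.~Kahn. Some conditional correlation inequalities for percolation and related processes. \emph{Random Structures Algorithms} \textbf{29}, 417--435 (2006).

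\bibitem[Blanc-Renaudie(2026)]{BR}
A.~Blanc-Renaudie. Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$. arXiv:2610.10502 (2026).

\bibitem[Boucheron et~al.(2005)]{BBLM}
S.~Boucheron, O.~Bousquet, G.~Lugosi and P.~Massart. Moment inequalities for functions of independent random variables. \emph{Ann. Probab.} \textbf{33}, 514--560 (2005).

\bibitem[Can and Nguyen(2024)]{CN}
V.~H. Can and V.~Q. Nguyen. Subdiffusive concentration for the chemical distance in Bernoulli percolation. arXiv:2406.14834 (2024).

\bibitem[Chabot(1998)]{Cha}
N.~Chabot. \emph{Forme asymptotique pour un mod\`ele \'epid\'emique en dimension sup\'erieure \`a trois}. Th\`ese de doctorat, Universit\'e de Provence (1998).

\bibitem[Cox and Durrett(1988)]{CD}
J.~T. Cox and R.~Durrett. Limit theorems for the spread of epidemics and forest fires. \emph{Stochastic Process. Appl.} \textbf{30}, 171--191 (1988).

\bibitem[Cox et~al.(1993)]{CGGK}
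J.~T. Cox, A.~Gandolfi, P.~S. Griffin and H.~Kesten. Greedy lattice animals I: upper bounds. \emph{Ann. Appl. Probab.} \textbf{3}, 1151--1169 (1993).

\bibitem[Damron and Kubota(2014)]{DK}
M.~Damron and N.~Kubota. Rate of convergence in first-passage percolation under low moments. arXiv:1406.3105 (2014).

\bibitem[Dembin(2022)]{Dem}
B.~Dembin. The variance of the graph distance in the infinite cluster of percolation is sublinear. arXiv:2203.01083 (2022).

\bibitem[Garet and Marchand(2009)]{GaM}
O.~Garet and R.~Marchand. Moderate deviations for the chemical distance in Bernoulli percolation. arXiv:0907.0698 (2009).

\bibitem[Gou\'er\'e(2026)]{Gou}
J.-B. Gou\'er\'e. On the proof of the Kozma-Nitzan conjecture. arXiv:2610.30063 (2026).

\bibitem[Grimmett and Marstrand(1990)]{GM}
G.~R. Grimmett and J.~M. Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} \textbf{430}, 439--457 (1990).

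\bibitem[Jorritsma(2026)]{Jor}
J.~Jorritsma. Exploration-based proof of the Kozma-Nitzan inequality. arXiv:2612.12949 (2026).

\bibitem[Kesten(1993)]{Kes}
H.~Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} \textbf{3}, 296--338 (1993).

\bibitem[Kozma and Nitzan(2024)]{KN}
G.~Kozma and S.~Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397 (2024).

\bibitem[Kuulasmaa(1982)]{Kuu}
K.~Kuulasmaa. The spatial general epidemic and locally dependent random graphs. \emph{J. Appl. Probab.} \textbf{19}, 745--758 (1982).

\bibitem[Leder(2026)]{Led}
J.~Leder. $\theta(p_c)=0$ for Bernoulli bond percolation on $\Z^d$ in all dimensions $d\ge2$, in Lean 4/Mathlib. Formalization, Anthropic, \url{https://github.com/anthropics/formal-math} (2026).

\bibitem[Mollison(1977)]{Mol}
D.~Mollison. Spatial contact models for ecological and epidemic spread. \emph{J. Roy. Statist. Soc. Ser. B} \textbf{39}, 283--326 (1977).

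\bibitem[OpenAI(2026)]{OAI}
OpenAI. Critical bond and site percolation on the cubic lattice. Preprint, \url{https://github.com/openai/math} (2026).

\bibitem[Tessera(2014)]{Tes}
R.~Tessera. Speed of convergence in first passage percolation and geodesicity of the average distance. arXiv:1410.1701 (2014).

\bibitem[Zhang(1993)]{Zha}
Y.~Zhang. A shape theorem for epidemics and forest fires with finite range interactions. \emph{Ann. Probab.} \textbf{21}, 1755--1781 (1993).

\end{thebibliography}
\end{document}
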